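\documentclass{article}
\usepackage{amsmath,amssymb}

\title{Concentration and small ball estimates for log-concave\\
measures in terms of centroid bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{Th}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Prop}{Proposition}
\newtheorem{lem}{Lemma}

\def\er{{\mathbb R}}
\def\Pr{{\mathbf P}}
\def\Ex{{\mathbf E}}
\def\law{{\mathcal L}}
\def\HS{{\mathrm{HS}}}
\def\tmu{\tilde{\mu}}

\begin{document}
\maketitle

\begin{abstract}
We study the optimal concentration inequality conjectured by Lata{\l}a and
Wojtaszczyk. We show that every centered log-concave probability measure
$\mu$ on $\er^{n}$ satisfies
\[
\mu(A+\beta Z_{p}(\mu))\geq\min\{1/2,\,e^{p}\mu(A)\},
\qquad \beta=(\ln n)^{1/2+o(1)},
\]
for all $p\geq2$ and all Borel sets $A$. Concentration of Lipschitz functions
in an arbitrary norm and small ball estimates in terms of width follow.
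\end{abstract}

\section{Introduction}

Lata{\l}a and Oleszkiewicz \cite{LO} derived their small ball estimate from
two properties of the Gaussian measure: the B-inequality and isoperimetry.
The first is now available for all even log-concave measures \cite{O1}. The
proper substitute for the second is the subject of a conjecture of Lata{\l}a
and Wojtaszczyk \cite{LW}.

Let $X$ have a centered log-concave law $\mu$ on $\er^{n}$. The
{\em centroid body} $Z_{p}=Z_{p}(\mu)$ is the convex set with support
function $\theta\mapsto(\Ex|\langle\theta,X\rangle|^{p})^{1/p}$. The
conjecture, posed for even $\mu$, asserts that
\begin{equation}
\label{CI}
\mu(A+\beta Z_{p})\geq\min\{1/2,\,e^{p}\mu(A)\}
\quad\mbox{for all $p\geq2$ and Borel sets $A$,}
\end{equation}
with a universal constant $\beta$. Half-spaces show that $Z_{p}$ cannot be
replaced by an essentially smaller set. For even $\mu$, (\ref{CI}) is
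equivalent, up to a universal factor in $\beta$, to the infimum convolution
inequality with the Cram\'er transform as the cost \cite[Section 3]{LW}.

The conjecture was verified in \cite{LW} for product measures and for
$\ell_{r}^{n}$ balls. The case $p=2$ is the Kannan--Lov\'asz--Simonovits
conjecture, which was proved very recently \cite{SZ,BKL}. Together with the
estimate of Lata{\l}a and Nayar \cite{LN} this gives $\beta\leq Cn^{1/3}$,
the best general bound that we have found in the literature. The related
comparison of weak and strong moments of norms is studied in \cite{Z}.

We prove (\ref{CI}) with $\beta$ of order $\sqrt{\ln n}\,(\ln\ln n)^{7/2}$.
We do not reach a universal constant. Section 2 reduces the result to two
statements about couplings, Section 3 contains the small ball estimates, and
the couplings are constructed in Section 4.

We now fix the notation and list the facts we need. The letters
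$C,c,C_{0},\ldots$ stand for positive universal constants and
$G,G_{0},G_{1},\ldots$ for independent standard Gaussian vectors, independent
of everything introduced before them. Throughout,
\[
\ell=\ln(16n),\qquad N=\ln\ell,\qquad s=\ell N,\qquad
\beta_{n}=\sqrt{\ell}\,N^{7/2}.
\]
The norm with unit ball $Z_{k}$ is denoted by $\|\cdot\|_{(k)}$, and
$T_{k}(\eta,\eta')$ is the infimum of $\Ex\|Y-Y'\|_{(k)}$ over all couplings
of $\eta$ and $\eta'$. Log-concavity gives
\begin{equation}
\label{reg}
Z_{k}\subset C\frac{k}{p}Z_{p}\quad\mbox{for }k\geq p\geq2.
\end{equation}
For $d\eta=\rho\,d\mu$ let $D(\eta\|\mu)=\int\ln\rho\,d\eta$ and
$J(\eta\|\mu)=\int|\nabla\ln\rho|^{2}d\eta$. We write $\law(Y|\alpha)$ for a
conditional law and $I(Y;\alpha)$ for mutual information. The formula of Guo,
Shamai and Verd\'u \cite{GSV} implies that for $O=W+\sigma G$
\begin{equation}
\label{mmse}
\Ex|W-\Ex(W|O)|^{2}\leq2\sigma^{2}I(W;O).
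\end{equation}

We will use three recent results on isotropic log-concave $\mu$. The first is
Letwin's bound \cite{Le} (see also \cite{BKL}):
\begin{equation}
\label{third}
\|\Ex\langle X,\theta\rangle X\otimes X\|_{\HS}^{2}\leq8|\theta|^{2}.
\end{equation}
The other two are due to Brazitikos \cite[Theorems 10.1 and 7.1]{Br}. There
is a convex body $\Omega$ with $\mu(\Omega)\geq1-1/(2n^{2})$ such that
$\tmu=\mu(\cdot|\Omega)$ satisfies the logarithmic Sobolev inequality
\begin{equation}
\label{lsi}
D(\eta\|\tmu)\leq\frac{\kappa}{2}J(\eta\|\tmu)\quad\mbox{for all }\eta,
\qquad\kappa=C\ell.
\end{equation}
Moreover, for $2\leq k\leq n$ and $t\geq C_{0}$ the polar body
$Z_{k}^{\circ}$ can be covered by
\begin{equation}
\label{net}
\exp\big(Ckt^{-2}\ln(e+nt^{2}/k)\big)
\mbox{ Euclidean balls of radius }t/\sqrt{k}.
\end{equation}
Note that $D(\tmu\|\mu)\leq n^{-2}$.

Decomposing a measure by Gaussian observations of small information is an idea
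of Eldan \cite{E}, which we use in the form given by El Alaoui and Montanari
\cite{EM}. For the use of Bayesian estimation in functional inequalities see
also \cite{LZ}. Here the observed quantity is the displacement in a transport
plan, or a nonlinear function of it.

\section{Main Results}

\begin{Th}
\label{sets}
Every centered log-concave probability measure on $\er^{n}$ satisfies
(\ref{CI}) with $\beta=C\beta_{n}$.
\end{Th}

\begin{Th}
\label{funct}
Let $X$ be a centered log-concave vector in $\er^{n}$ and let $f$ be
$1$-Lipschitz with respect to an arbitrary norm $\|\cdot\|$. Then for $p\geq2$
\[
(\Ex|f(X)-\Ex f(X)|^{p})^{1/p}\leq C\beta_{n}\sigma_{p},\qquad
\sigma_{p}=\sup_{\|\theta\|_{*}\leq1}(\Ex|\langle\theta,X\rangle|^{p})^{1/p}.
\]
\end{Th}

Call $\mu$ {\em regular} if it is isotropic and has density $e^{-V}$ on a
convex body with smooth boundary, where $V$ is smooth and convex. The proofs
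rest on two propositions about regular measures. The first splits the
problem into pieces which differ by little more than a translation, and the
second treats one such piece.

\begin{Prop}
\label{pieces}
Let $2\leq p\leq n$ and let $\nu\leq e^{p}\mu$ be a probability measure.
There are random vectors $Y_{0}\sim\tmu$, $Y_{1}\sim\nu$ and $\alpha$ such
that, with $U=Y_{1}-Y_{0}$,
\[
I(\alpha;(Y_{0},Y_{1}))\leq CNp,\qquad
\Ex|U-\Ex(U|\alpha)|^{2}\leq CN^{2}sp.
\]
\end{Prop}

\begin{Prop}
\label{onepiece}
Let $k\geq2$, $D(\mu_{0}\|\tmu)\leq k$ and $D(\mu_{1}\|\mu)\leq k$. Suppose
that some coupling $(X_{0},X_{1})$ of $\mu_{0}$ and $\mu_{1}$ satisfies
$\Ex|X_{1}-X_{0}-b|^{2}\leq sk$, where $b=\Ex(X_{1}-X_{0})$. Then
$T_{k}(\mu_{0},\mu_{1})\leq CN\sqrt{s}$.
\end{Prop}

We also need the following standard fact.

\begin{lem}
\label{bary}
Let $k\geq2$ and $Y\sim\eta$. For any random element $\xi$,
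\[
\Ex\|\Ex(Y|\xi)\|_{(k)}\leq C\Big(1+\frac{D(\eta\|\mu)+I(Y;\xi)}{k}\Big).
\]
If $k\geq n$, then $\Ex\|Y\|_{(k)}\leq C(1+D(\eta\|\mu)/k)$.
\end{lem}

{\bf Proof.} By (\ref{reg}), $\Ex\exp(ck\langle\theta,X\rangle)\leq e^{Ck}$
for $\theta\in Z_{k}^{\circ}$. The variational formula for entropy gives
$ck\|\Ex Y\|_{(k)}\leq Ck+D(\eta\|\mu)$. Apply this to $\law(Y|\xi)$ and use
$\Ex D(\law(Y|\xi)\|\mu)=D(\eta\|\mu)+I(Y;\xi)$. For the second claim, a
$1/2$-net of $Z_{k}^{\circ}$ in its own norm gives
$\Ex\exp(ck\|X\|_{(k)}/2)\leq5^{n}e^{Ck}$.\hfill$\Box$

\medskip

{\bf Proof of Theorem \ref{funct}.} After passing to the span of the support
and applying a linear map, $\mu$ is isotropic. It is then a weak limit of
regular measures, with convergence of all moments, so we may take $\mu$
regular. We claim that
\begin{equation}
\label{transp}
T_{p}(\tmu,\nu)\leq C\beta_{n}\quad\mbox{whenever }\nu\leq e^{p}\mu.
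\end{equation}
For $p>n$ this follows from Lemma \ref{bary}. For $p\leq n$ use Proposition
\ref{pieces}, and let $\mu_{i}^{\alpha}=\law(Y_{i}|\alpha)$ and
\[
k_{\alpha}=p+D(\mu_{0}^{\alpha}\|\tmu)+D(\mu_{1}^{\alpha}\|\mu)
+s^{-1}\Ex\big(|U-\Ex(U|\alpha)|^{2}\,\big|\,\alpha\big).
\]
Then $\Ex k_{\alpha}\leq CN^{2}p$. Convexity of $T_{p}$, (\ref{reg}) and
Proposition \ref{onepiece} yield
\[
T_{p}(\tmu,\nu)\leq\Ex T_{p}(\mu_{0}^{\alpha},\mu_{1}^{\alpha})
\leq CN\sqrt{s}\,\frac{\Ex k_{\alpha}}{p}\leq C\beta_{n}.
\]

Since (\ref{transp}) applies also to $\nu=\mu$, we have
$T_{q}(\mu,\mu(\cdot|A))\leq C\beta_{n}$ if $\mu(A)\geq e^{-q}$ and
$q\geq p$. By (\ref{reg}), $f$ is $C\sigma_{p}q/p$-Lipschitz in
$\|\cdot\|_{(q)}$. Taking for $A$ the upper and lower level sets of $f$ we get
\[
\Pr(|f(X)-\Ex f(X)|>C\beta_{n}\sigma_{p}q/p)\leq2e^{-q}
\quad\mbox{for }q\geq p.
\]
It remains to integrate this estimate.\hfill$\Box$

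\medskip

{\bf Proof of Theorem \ref{sets}.} We may assume that $\mu$ has a density,
$A$ is compact and $\mu(A)=e^{-q}>0$. If $q\leq4p$, let $f$ be the distance
to $A$ in $\|\cdot\|_{(4p)}$. As $f=0$ on $A$, Theorem \ref{funct} with
exponent $4p$ gives $\Ex f(X)\leq C\beta_{n}$. Thus
$\mu(A+C\beta_{n}Z_{p})\geq1/2$.

Let $q>4p$. Theorem \ref{funct}, H\"older's inequality and Kantorovich
duality give $T_{q}(\mu(\cdot|A),\mu)\leq C\beta_{n}$. Condition a coupling
which realizes this bound on the event, of probability at least $1/2$, that
the displacement lies in $C\beta_{n}Z_{q}$. Next, couple the two resulting
marginals optimally for the square of a smooth, strongly convex norm that is
$2$-equivalent to $\|\cdot\|_{(q)}$, and condition in the same way once more.
We obtain a coupling $(X_{0},X_{1})$, optimal between its own marginals, with
\[
\law(X_{0})\leq4\mu(\cdot|A),\qquad\law(X_{1})\leq4\mu,\qquad
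X_{1}-X_{0}\in C\beta_{n}Z_{q}.
\]
Entropy relative to $\mu$ is convex along $X_{t}=(1-t)X_{0}+tX_{1}$
(see \cite{Oh}), so $D(\law(X_{t})\|\mu)\leq(1-t)q+\ln4$. For $t=2p/q$ we
have $X_{t}\in A+C\beta_{n}Z_{p}$ by (\ref{reg}). Hence this set has measure
at least $e^{2p-q}/4\geq e^{p}\mu(A)$.\hfill$\Box$

\section{Some applications}

Let $\beta=C\beta_{n}$ be the constant from Theorem \ref{sets}. For the
Gaussian measure $Z_{p}$ is a Euclidean ball of radius of order $\sqrt{p}$.
So for a general measure the largest $p$ with $Z_{p}\subset K$ plays the role
of the squared inradius of $K$.

\begin{Th}
\label{small}
Let $\mu$ be even and log-concave and let $K$ be a symmetric convex set with
$\mu(K)<1/2$. If $p\geq2$ and $2\beta Z_{p}\subset K$, then
\[
\mu(tK)\leq t^{p}\mu(K)\quad\mbox{for }0<t\leq1/2.
\]
\end{Th}

{\bf Proof.} We argue as in \cite{LO}. Since
$\frac12K+\beta Z_{p}\subset K$, Theorem \ref{sets} gives
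$\mu(\frac12K)\leq e^{-p}\mu(K)$. The B-inequality \cite{O1} says that
$u\mapsto\ln\mu(e^{u}K)$ is concave, which extends the estimate to all
$t\leq1/2$.\hfill$\Box$

\begin{Cor}
Let $X$ be a symmetric log-concave vector in $(\er^{n},\|\cdot\|)$ and let
$M$ be the median of $\|X\|$. For $p\geq2$,
\[
(\Ex\|X\|^{p})^{1/p}\leq\Ex\|X\|+C\beta_{n}\sigma_{p}.
\]
If $2\beta\sigma_{p}<M$, then $\Pr(\|X\|\leq tM)\leq t^{p}/2$ for
$0<t\leq1/2$, and all moments of $\|X\|$ of order between $-p/2$ and $p$ are
comparable to $M$ with universal constants.
\end{Cor}

{\bf Proof.} The first inequality is Theorem \ref{funct} for $f=\|\cdot\|$.
For the second apply Theorem \ref{small} to balls of radii increasing to $M$.
Integration of this bound handles the negative moments, and
$\Ex\|X\|\leq CM$ by Borell's lemma.\hfill$\Box$

\section{Construction of the couplings}

In this section $\mu$ is regular and $(P_{t})$ is the semigroup generated by
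$\Delta-\nabla V\cdot\nabla$ with Neumann boundary conditions. Three lemmas
precede the constructions.

We say that $O$ is an {\em observation} of $Y$ if its conditional law, given
all variables introduced before it, has a density $\pi(o|Y)$. Its
{\em Fisher information} is ${\mathcal F}=\Ex|\nabla_{y}\ln\pi(O|Y)|^{2}$.
All our observations are finite sequences of Gaussian measurements of
Lipschitz functions of $Y$. In particular $\nabla_{y}\ln\pi(O|Y)$ has
conditional mean zero given $Y$.

\begin{lem}
\label{info}
Let $X_{0},Y,\alpha$ be jointly distributed and let
$Y=X_{0}+b(\alpha)+w$. For any observation $O$ of $Y$,
\[
I(O;Y)\leq I(\alpha;Y)+C\Big(sJ(\law(Y)\|\mu)+s{\mathcal F}
+\frac{\Ex|w|^{2}}{s}+\frac1N\,\Ex D(\law(X_{0}|\alpha)\|\tmu)\Big).
\]
\end{lem}

{\bf Proof.} Write $\law(Y)=\rho\mu$, $J=J(\law(Y)\|\mu)$ and
$Y^{u}=Y+\sqrt{u}G$, where $u\in[2s,3s]$. Then
$I(O;Y)=I(O;Y|Y^{u})+I(O;Y^{u})$.

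Let $\mu^{y}$ be the probability measure proportional to
$e^{-|x-y|^{2}/2u}\mu(dx)$. It is $1/u$-strongly log-concave, and the law of
$Y$ given $(Y^{u},O)=(y,o)$ is proportional to $\rho\,\pi(o|\cdot)\mu^{y}$.
The Bakry--\'Emery inequality gives
\begin{equation}
\label{local}
I(O;Y|Y^{u})\leq\Ex D(\law(Y|Y^{u},O)\|\mu^{Y^{u}})
\leq\frac u2(J+{\mathcal F}).
\end{equation}
If $\pi_{u}(o|y)$ is the density of $O$ given $Y^{u}=y$, then
\[
\nabla_{y}\ln\pi_{u}(O|Y^{u})=u^{-1}\big(\Ex(Y|Y^{u},O)-\Ex(Y|Y^{u})\big).
\]
The $L^{2}$ norm of the right side can only grow if $\Ex(Y|Y^{u})$ is
replaced by the barycenter of $\mu^{Y^{u}}$. By Talagrand's inequality the
barycenters of $\eta$ and $\mu^{y}$ are at squared distance at most
$2uD(\eta\|\mu^{y})$. So (\ref{local}) implies
\begin{equation}
\label{fish}
\Ex|\nabla_{y}\ln\pi_{u}(O|Y^{u})|^{2}\leq J+{\mathcal F}.
\end{equation}

Let $\eta_{\alpha,u}=\tmu*{\mathcal N}(b(\alpha),u\,\mathrm{Id})$. This
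measure satisfies (\ref{lsi}) with $\kappa+u\leq Cs$ in place of $\kappa$. Put
\[
e(u)=\Ex D(\law(Y^{u}|\alpha)\|\eta_{\alpha,u}),\qquad
j(u)=\Ex J(\law(Y^{u}|\alpha)\|\eta_{\alpha,u}).
\]
Choose $\alpha'$ so that $(\alpha',Y^{u})$ has the law of $(\alpha,Y^{u})$ and
$\alpha'$ is independent of $O$ given $Y^{u}$. Then $\law(Y^{u}|O,\alpha')$ is
proportional to $\pi_{u}(O|\cdot)\law(Y^{u}|\alpha')$. By the logarithmic
Sobolev inequality and (\ref{fish}),
\begin{align}
I(O;Y^{u})&\leq I(\alpha';Y^{u})
+\Ex D(\law(Y^{u}|O,\alpha')\|\eta_{\alpha',u})\nonumber\\
&\leq I(\alpha;Y)+Cs\,(j(u)+J+{\mathcal F}).\label{global}
\end{align}

De Bruijn's identity $e'=-j/2$ allows us to choose $u$ with
$sj(u)\leq2e(2s)$. The same identity and the logarithmic Sobolev inequality
show, as in \cite{CCSW}, that convolving both measures with
${\mathcal N}(0,s\,\mathrm{Id})$ multiplies the entropy relative to $\tmu$ by
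at most $\kappa/(\kappa+s)\leq C/N$. Now represent $Y^{2s}-b(\alpha)$ as
$(X_{0}+\sqrt{s}G_{1})+(w+\sqrt{s}G_{2})$. Given $\alpha$ and the first
summand, the entropy of the second relative to
${\mathcal N}(0,s\,\mathrm{Id})$ is at most the conditional mean of
$|w|^{2}/2s$, by convexity. The chain rule and data processing give
\[
e(2s)\leq\frac CN\,\Ex D(\law(X_{0}|\alpha)\|\tmu)+\frac{\Ex|w|^{2}}{2s}.
\]
Adding (\ref{local}) and (\ref{global}) finishes the proof.\hfill$\Box$

\medskip

The next lemma collects known properties of the entropic interpolation.

\begin{lem}
\label{bridge}
Let $\nu_{0},\nu_{1}$ have bounded densities with respect to $\mu$. There are
smooth vector fields $v_{t}$, $0<t<1$, and a process $(Y_{t})_{t\in[0,1]}$
with $Y_{t}'=v_{t}(Y_{t})$, $Y_{0}\sim\nu_{0}$ and $Y_{1}\sim\nu_{1}$, with
the following properties. The function $H(t)=D(\law(Y_{t})\|\mu)$ is
continuous,
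\begin{equation}
\label{conv}
H''(t)\geq\Ex\|\nabla v_{t}(Y_{t})\|_{\HS}^{2},
\end{equation}
and for $0<\tau\leq1$
\begin{equation}
\label{action}
\int_{0}^{\tau}\Big(\Ex\Big|v_{t}(Y_{t})-\frac{Y_{\tau}-Y_{0}}{\tau}\Big|^{2}
+s^{2}J(\law(Y_{t})\|\mu)\Big)dt\leq2s(H(0)+H(\tau)).
\end{equation}
\end{lem}

{\bf Proof.} By \cite{GT} there are bounded $f,g\geq0$ such that the measures
$\nu_{t}=f_{t}g_{t}\mu$, with $f_{t}=P_{st}f$ and $g_{t}=P_{s(1-t)}g$, join
$\nu_{0}$ to $\nu_{1}$. Their velocity is $v_{t}=s\nabla\ln(g_{t}/f_{t})$,
and on each interval $[0,\tau]$ this curve minimizes
\[
{\mathcal A}=\int_{0}^{\tau}\Big(\int|v_{t}|^{2}d\nu_{t}
+s^{2}J(\nu_{t}\|\mu)\Big)dt
\]
among curves with the same endpoints. Let $Y_{t}$ be the flow of $v_{t}$
started from $Y_{1/2}\sim\nu_{1/2}$. It extends to $t=0,1$ because
${\mathcal A}<\infty$.

Differentiating $H$ twice and using Bochner's formula (see \cite{Co}) we get
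\[
H''\geq2s^{2}\int\big(\|\nabla^{2}\ln f_{t}\|_{\HS}^{2}
+\|\nabla^{2}\ln g_{t}\|_{\HS}^{2}\big)d\nu_{t}.
\]
The omitted terms are nonnegative, since $V$ and its domain are convex. This
gives (\ref{conv}).

Take as a competitor the quadratic Wasserstein geodesic from $\nu_{0}$ to
$\nu_{\tau}$, with $P_{s\min(t,\tau-t)}$ applied at time $t$. The estimate
for such curves proved in \cite{MTV} gives
\[
{\mathcal A}\leq\tau^{-1}W_{2}^{2}(\nu_{0},\nu_{\tau})+2s(H(0)+H(\tau)).
\]
Since $W_{2}^{2}(\nu_{0},\nu_{\tau})\leq\Ex|Y_{\tau}-Y_{0}|^{2}$, we obtain
(\ref{action}) by expanding the square.\hfill$\Box$

\medskip

The last lemma splits a vector into a part controlled by centroid bodies and
a part whose derivative has small Hilbert--Schmidt norm.

\begin{lem}
\label{split}
There are smooth maps $z,\Gamma\colon\er^{n}\to\er^{n}$ with
$u=2z(u)+\Gamma(u)$ such that $\Gamma$ is $1$-Lipschitz and, for all $k\geq2$,
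\[
\|\nabla\Gamma(u)\|_{\HS}\leq|u|,\qquad\|z(u)\|_{(k)}\leq C(1+|u|^{2}/k).
\]
\end{lem}

{\bf Proof.} Let $\Lambda(\theta)=\ln\Ex e^{\langle\theta,X\rangle}$ and
$d\mu_{\theta}=e^{\langle\theta,x\rangle-\Lambda(\theta)}d\mu$. Define
$\theta$ by $\theta+\nabla\Lambda(\theta)=u$, and put
$z=\nabla\Lambda(\theta)$ and $\Gamma=\theta-z$. The point $z$ is the
barycenter of $\mu_{\theta}$, and
$D(\mu_{\theta}\|\mu)\leq\langle\theta,z\rangle\leq|u|^{2}/4$. So the bound
on $z$ follows from Lemma \ref{bary}.

Let $\Sigma_{t}$ be the covariance of $\mu_{t\theta}$, so that
$\Sigma_{0}=\mathrm{Id}$. By (\ref{third}) for the isotropic image of
$\mu_{t\theta}$, for almost every $t$
\[
\frac{d}{dt}\|\ln\Sigma_{t}\|_{\HS}
\leq\|\Sigma_{t}^{-1/2}\Sigma_{t}'\Sigma_{t}^{-1/2}\|_{\HS}
\leq\sqrt{8\langle\Sigma_{t}\theta,\theta\rangle}.
\]
Thus
\[
\|\ln\Sigma_{1}\|_{\HS}^{2}
\leq8\int_{0}^{1}\langle\Sigma_{t}\theta,\theta\rangle dt
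=8\langle\theta,z\rangle\leq2|u|^{2}.
\]
Finally
$\nabla\Gamma=(\mathrm{Id}-\Sigma_{1})(\mathrm{Id}+\Sigma_{1})^{-1}
=-\tanh(\frac12\ln\Sigma_{1})$, which gives both bounds on
$\Gamma$.\hfill$\Box$

\medskip

{\bf Proof of Proposition \ref{pieces}.} Apply Lemma \ref{bridge} to
$\nu_{0}=\tmu$ and $\nu_{1}=\nu$, and let $\omega=(Y_{t})_{t\in[0,1]}$.
Starting from a constant $\alpha_{0}$ we construct
$\alpha_{1},\alpha_{2},\ldots$, and we keep track of
\[
i_{j}=I(\alpha_{j};\omega),\qquad
m_{j}=1+\frac{\Ex|U-\Ex(U|\alpha_{j})|^{2}}{sp}.
\]
H\"older's inequality gives
$\Ex|Y_{1}|^{2}\leq e^{2}(\Ex|X|^{p})^{2/p}\leq Cnp^{2}$, so
$m_{0}\leq Cn^{2}$.

Suppose that $m_{j}\leq m_{0}$ and let
$\varepsilon=1/(4\sqrt{m_{j}})\geq c/n$. By convexity
$0\leq H(t)\leq n^{-2}+tp\leq C\varepsilon p$ on $[0,4\varepsilon]$, and
hence $\int_{\varepsilon}^{2\varepsilon}H''\leq Cp$. Use (\ref{conv}), and
(\ref{action}) with $\tau=2\varepsilon$ and with $\tau=1$. By Markov's
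inequality there is $t\in[\varepsilon,2\varepsilon]$ for which
\[
\Ex\|\nabla v_{t}(Y_{t})\|_{\HS}^{2}\leq\frac{Cp}{\varepsilon},\qquad
J(\law(Y_{t})\|\mu)\leq\frac{Cp}{s},\qquad
\Ex|v_{t}(Y_{t})-U|^{2}\leq\frac{Csp}{\varepsilon}.
\]
Inequality (\ref{action}) with $\tau=1$ also gives
$\Ex|Y_{t}-Y_{0}-tU|^{2}\leq Csp$. By the choice of $\varepsilon$, the vector
$w=Y_{t}-Y_{0}-t\Ex(U|\alpha_{j})$ therefore satisfies $\Ex|w|^{2}\leq Csp$.

Define
\[
\alpha_{j+1}=v_{t}(Y_{t})+\sqrt{s/\varepsilon}\,G_{j}.
\]
This is an observation of $Y_{t}$ with ${\mathcal F}\leq Cp/s$, and
$i_{j+1}=I(\alpha_{j+1};Y_{t})$. Since $Y_{0}\sim\tmu$, we have
$\Ex D(\law(Y_{0}|\alpha_{j})\|\tmu)\leq i_{j}$. Lemma \ref{info} gives
\[
i_{j+1}\leq(1+C/N)i_{j}+Cp.
\]
Fix $C_{1}$ such that $m_{0}^{2^{-j}}\leq2$ for some integer $j\leq C_{1}N$.
During the first $C_{1}N$ steps we have $i_{j+1}\leq CNp$. For these steps
(\ref{mmse}) yields
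\[
\Ex|U-\Ex(U|\alpha_{j+1})|^{2}
\leq2\Ex|U-v_{t}(Y_{t})|^{2}+\frac{4s}{\varepsilon}\,i_{j+1}
\leq\frac{CNsp}{\varepsilon},
\]
that is, $m_{j+1}\leq C_{2}N\sqrt{m_{j}}$ with $C_{2}\geq1$. We stop as soon
as $m_{j}\leq2(C_{2}N)^{2}$. Until then $m_{j}$ decreases and
$m_{j}\leq(C_{2}N)^{2}m_{0}^{2^{-j}}$. So we stop within $C_{1}N$ steps, and
the last $\alpha_{j}$ has the required properties.\hfill$\Box$

\medskip

{\bf Proof of Proposition \ref{onepiece}.} Note that
$D(\mu_{0}\|\mu)\leq k+1$. By Lemma \ref{bary} we may assume that $k\leq n$.
We may also take $(X_{0},X_{1})$ optimal for the quadratic Euclidean cost,
since $b$ does not depend on the coupling.

Let $\bar{X}=(X_{0}+X_{1})/2$. The support of an optimal plan is monotone. By
Minty's parametrization and Kirszbraun's theorem,
$X_{1}-X_{0}-b=F(\bar{X})$ for a $2$-Lipschitz map
$F\colon\er^{n}\to\er^{n}$. Displacement convexity gives
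$D(\law(\bar{X})\|\mu)\leq k+1$.

Along the semigroup $P_{t}$ the entropy decreases at rate $J$ and the
$W_{2}$-speed is at most $\sqrt{J}$. Running it from $\law(\bar{X})$ for a
suitable time $t\leq\sqrt{s}$, we find a vector $Y$, coupled with
$(X_{0},X_{1})$, such that
\begin{equation}
\label{smooth}
\Ex|Y-\bar{X}|^{2}\leq Cq,\qquad sJ(\law(Y)\|\mu)\leq Cq,\qquad
\mbox{where }q=k\sqrt{s}.
\end{equation}
In particular $\Ex|F(Y)|^{2}\leq Csk$ and $\Ex|Y-X_{0}-b/2|^{2}\leq Csk$.
Lemma \ref{info} with constant $\alpha$ shows that every observation $O$ of
$Y$ satisfies
\begin{equation}
\label{budget}
I(O;Y)\leq C(q+s{\mathcal F}).
\end{equation}

We now alternate Lemma \ref{split} with Gaussian measurements. Let
$\lambda=a\sqrt{s}$, where the universal constant $a\geq1$ will be chosen
below. Put $U_{0}=F(Y)$, $d_{j}=\Ex|U_{j}|^{2}$ and
$\sigma_{j}^{2}=d_{j}/(a^{2}q)$, and define
\[
W_{j}=\lambda\Gamma(U_{j}/\lambda),\qquad
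O_{j}=W_{j}+\sigma_{j}G_{j},\qquad
U_{j+1}=W_{j}-\Ex(W_{j}|O_{0},\ldots,O_{j}).
\]
We perform $r=\lceil\log_{2}s\rceil\leq CN$ steps, or stop earlier and
decrease $r$ if some $d_{j}$ vanishes.

By induction, $U_{j}$ is a $2$-Lipschitz function of $Y$ when
$O_{0},\ldots,O_{j-1}$ are fixed. Lemma \ref{split} then gives
\[
\sigma_{j}^{-2}\Ex\|\nabla_{y}W_{j}\|_{\HS}^{2}
\leq\frac{4d_{j}}{\lambda^{2}\sigma_{j}^{2}}=\frac{4q}{s}.
\]
For the observation $(O_{0},\ldots,O_{j-1})$ we have
$\nabla_{y}\ln\pi=\sum_{i<j}(\nabla_{y}W_{i})^{T}G_{i}/\sigma_{i}$, and the
summands are orthogonal in $L^{2}$. So its Fisher information is at most
$4jq/s$. Writing $h_{j}=I(O_{j};Y|O_{0},\ldots,O_{j-1})$, we deduce from
(\ref{budget}) that
\[
h_{0}+\ldots+h_{j-1}\leq C_{3}jq,
\]
where $C_{3}\geq1$ does not depend on $a$. On the other hand (\ref{mmse}),
applied conditionally, gives
$d_{j+1}\leq2\sigma_{j}^{2}h_{j}=2d_{j}h_{j}/(a^{2}q)$. Take $a^{2}=4C_{3}$.
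By the inequality between the arithmetic and geometric means,
\[
d_{j}\leq d_{0}(2C_{3}/a^{2})^{j}\leq C2^{-j}sk.
\]

Let $S=2\lambda\sum_{j<r}z(U_{j}/\lambda)$. Since
$d_{j}/\lambda^{2}\leq Ck$, Lemma \ref{split} gives
\begin{equation}
\label{S}
\Ex\|S\|_{(k)}\leq CN\sqrt{s}.
\end{equation}
Let $O=(O_{0},\ldots,O_{r-1})$ and $Q=X_{1}-X_{0}-S$. Summing the identities
$U_{j}=2\lambda z(U_{j}/\lambda)+W_{j}$ we see that $Q$ is the sum of a
function of $O$ and of
\[
R=U_{r}+F(\bar{X})-F(Y).
\]
By (\ref{smooth}) and the choice of $r$, $\Ex|R|^{2}\leq Cq$.

It remains to estimate $Q$. Choose measurably $\theta\in Z_{k}^{\circ}$ with
$\langle\theta,Q\rangle=\|Q\|_{(k)}$. Use (\ref{net}) with $t=C_{0}s^{1/4}$
and let $\theta'$ be the center of a ball containing $\theta$. Then $\theta'$
takes at most $e^{Cq}$ values, so $\xi=(O,\theta')$ satisfies
\[
I(X_{i};\xi)\leq I(Y;O)+Cq\leq CNq,\qquad i=0,1.
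\]
Lemma \ref{bary} and (\ref{S}) give
\[
\Ex\|\Ex(Q|\xi)\|_{(k)}\leq CNq/k+CN\sqrt{s}\leq CN\sqrt{s}.
\]
Moreover $Q-\Ex(Q|\xi)=R-\Ex(R|\xi)$ and $\theta'$ is a function of $\xi$,
whence
\[
\Ex\langle\theta,Q-\Ex(Q|\xi)\rangle
=\Ex\langle\theta-\theta',R-\Ex(R|\xi)\rangle
\leq C\frac{s^{1/4}}{\sqrt{k}}\sqrt{q}=C\sqrt{s}.
\]
Thus $\Ex\|Q\|_{(k)}\leq CN\sqrt{s}$, and (\ref{S}) completes the
proof.\hfill$\Box$

\medskip

{\bf Remark.} We have not tried to optimize the power of $N$. The factor
$\sqrt{\ell}$ is the square root of the constant in (\ref{lsi}), and the
product exponential measure shows that this constant cannot be of smaller
order than $\ell$. To lower the exponent $1/2$ one would therefore need a
replacement for (\ref{lsi}).

\end{document}
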